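\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}[theorem]{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\dec}{\delta_{\mathrm{dec}}}
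\newcommand{\poly}{\mathrm{poly}}
\newcommand{\zz}{\mathbin{\text{\textcircled{\small z}}}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\title{Linear-Time List Decoding of Expander Codes up to Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit codes of any rate $\rho$ that can be encoded in linear time, and list decoded from a $1-\rho-\eps$ fraction of errors in deterministic linear time. The lists have size at most $\lceil 1/\eps\rceil$ and the alphabet has size $2^{\poly(1/\eps)}$. The codes come from Alon--Edmonds--Luby (AEL) distance amplification on an iterated zig-zag product. Tanner codes on these graphs can likewise be list decoded in deterministic linear time, to any radius below their designed distance.

With randomization, no special graph is needed: we list decode Tanner and AEL codes in linear time on every sufficiently good spectral expander. Earlier decoders for these codes at these radii took randomized time $n\cdot\mathrm{polylog}(n)$ or deterministic polynomial time. Both results rest on new linear-time algorithms for weak regularity.
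\end{abstract}

\section{Introduction}

Codes built from expander graphs owe much of their appeal to the speed of their decoders. The Tanner codes of Sipser and Spielman~\cite{SS96} and the distance amplified codes of Alon, Edmonds and Luby~\cite{AEL95} can both be unique decoded deterministically, with constant work per symbol~\cite{Zem01,GI05}. Unique decoding stops at half the distance, however. To approach the capacity of $1-\rho$ errors at rate $\rho$, the decoder must be allowed to return a list.

The thesis of Srivastava~\cite{Sri24}, in a chapter based on~\cite{JST23}, list decodes both families up to the Johnson bound in polynomial time, with a large exponent. It also shows that AEL codes achieve capacity combinatorially, and asks for a matching decoder, ideally one running in linear time. Srivastava and Tulsiani~\cite{ST25} and Jeronimo and Singh~\cite{JS25} have since given randomized decoders that reach capacity in time $n\cdot\mathrm{polylog}(n)$. The recent survey of Kumar and Ron-Zewi~\cite{KR26} lists truly linear-time encoding and list decoding at capacity as an open problem, for any family of codes. In this work we solve this problem, with deterministic algorithms.

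\subsection{Our Results}

Throughout, $n$ is the number of vertices on each side of a $d$-regular bipartite graph with normalized second singular value at most $\lambda$. All other parameters are constants.

\paragraph{Tanner codes.}
A Tanner code labels the edges of the graph so that every vertex sees a codeword of an inner code $\cC_0$. If $\cC_0$ has distance $\delta_0$, the designed distance is $\delta_0(\delta_0-\lambda)$.

\begin{theorem}[Informal version of Theorem~\ref{thm:tanner}]\label{thm:intro-tanner}
Suppose that $\cC_0$ has distance $\delta_0$, and lists of size at most $K$ at a radius $\tau\le\delta_0$. Then the Tanner code can be list decoded up to radius $\delta_0\tau-\eps$ in time $O(n)$,
\begin{enumerate}
\item[(i)] by a randomized algorithm, on every expander with $\lambda\le(\eps/2K)^{O(1)}$, and
\item[(ii)] by a deterministic algorithm, on an explicit family of expanders of degree $(2K/\eps)^{O(1)}$.
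\end{enumerate}
\end{theorem}

A random inner code allows $\tau=\delta_0$ with $K$ independent of $d$, so the radius approaches the designed distance.

\paragraph{Distance amplified codes.}
An AEL code writes an outer codeword on the left vertices, spreads each symbol over the incident edges using $\cC_0$, and reads the result at the right vertices.

\begin{theorem}[Informal version of Theorem~\ref{thm:ael}]\label{thm:intro-ael}
Let $\cC_0$ be as above, and let the outer code be unique decodable from radius $\dec$ in linear time. Then the AEL code can be list decoded up to radius $\tau-\eps$ in time $O(n)$, in both senses of Theorem~\ref{thm:intro-tanner}, with $\eps\dec$ in place of $\eps$ in the conditions on the graph. The same holds for list recovery.
\end{theorem}

A suitable choice of components gives our main result.

\begin{theorem}[Informal version of Theorem~\ref{thm:capacity}]\label{thm:intro-capacity}
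For all $\rho,\eps>0$ with $\rho+\eps<1$, there is an explicit family of $\F_2$-linear codes of rate at least $\rho$, over an alphabet of size $2^{\poly(1/\eps)}$, whose lists at radius $1-\rho-\eps$ have size at most $\lceil1/\eps\rceil$. Encoding, and list decoding up to this radius, both take deterministic time $O(n)$.
\end{theorem}

For fixed $\rho$, the list size is optimal up to a constant factor~\cite{ST20}. Table~\ref{tab} compares the result with earlier decoders. By concatenation we also obtain binary codes of rate $\Omega(\eps^3)$, the rate achieved in~\cite{GR08}, that are list decodable up to radius $1/2-\eps$ in deterministic linear time (Corollary~\ref{cor:binary}).

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|c|c|}
\hline
Reference & List size & Alphabet size & Decoding time & Deterministic?\\
\hline\hline
\cite{CZ25,AHS25} & $O(1/\eps)$ & $n^{\poly(1/\eps)}$ & $n\cdot\mathrm{polylog}(n)$ & Yes\\
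\cite{JMST25} & $O(1/\eps)$ & $\exp\exp(\poly(1/\eps))$ & $n^{O_\eps(1)}$ & Yes\\
\cite{ST25} & $\exp(\poly(1/\eps))$ & $\exp(\poly(1/\eps))$ & $n\cdot\mathrm{polylog}(n)$ & No\\
\cite{ST25,JS25} & $O(1/\eps)$ & $\exp\exp(\poly(1/\eps))$ & $n\cdot\mathrm{polylog}(n)$ & No\\
\cite{FRW26} & $O_\eps(1)$ & $O_\eps(1)$ & $n^{1+\eps}$ & Yes\\
\hline
This work & $\lceil1/\eps\rceil$ & $\exp(\poly(1/\eps))$ & $O(n)$ & Yes\\
\hline
\end{tabular}
\caption{Some explicit codes of rate $\rho$ decodable up to radius $1-\rho-\eps$, for fixed $\eps$.}
\label{tab}
\end{table}

\subsection{Related work}

The works closest to ours are~\cite{ST25,JS25}. They reduce list decoding of Tanner and AEL codes to the weak regularity lemma of Frieze and Kannan~\cite{FK96}, following its use for Ta-Shma's codes in~\cite{JST21}. Section~\ref{sec:decoding} is a short version of their reduction, and our decoding radii are theirs. Our contribution is to compute the regular partition in linear time. Guruswami and Indyk~\cite{GI03} gave linear-time list decodable codes much earlier, at rates far below capacity.

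Our deterministic algorithm uses the zig-zag product~\cite{RVW02}. Like the algorithm of~\cite{JST21}, it applies a dense model theorem~\cite{RTTV08,TTV09} repeatedly. Our randomized algorithm estimates matrix powers by random walks that meet in the middle. This idea appears in PageRank estimation~\cite{LBG16} and in spectral clustering oracles~\cite{GKLMS21}; we iterate it over a sequence of scales.

Optimal list sizes for AEL codes were first proved in~\cite{JMST25}. Goyal, Guruswami and Hsieh~\cite{GGH26} showed that AEL codes are subspace designs, which implies such bounds by the work of Chen and Zhang~\cite{CZ25}. Both analyses of AEL need doubly exponential alphabets. Liu~\cite{Liu26} has since constructed subspace design codes over singly exponential alphabets, so the novelty in our alphabet bound is that it comes with linear-time algorithms. To obtain it we place a random gadget inside a zig-zag product, in the spirit of~\cite{CRVW02}.

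\subsection{Future Work}

Three gaps remain. First, we do not know a \emph{deterministic} linear-time decoder for \emph{every} good expander. Our randomized decoder also needs a polynomially smaller $\lambda$ than that of~\cite{ST25}. Second, the constant hidden in the decoding time of Theorem~\ref{thm:intro-capacity} is doubly exponential in $\poly(1/\eps)$, and one would like it to be polynomial. Finally, random codes need an alphabet of size only $2^{O(1/\eps)}$.

\section{A Technical Overview}

\paragraph{Decoding from a regular partition.}
Local decoding leaves a few candidates at each left vertex. If we knew the set $S$ of uncorrupted right vertices, we could recognize the correct candidate, since it has no disagreements on edges into $S$. Weak regularity partitions the right vertices into $O(1)$ parts so that these disagreement counts depend, approximately, only on the density of $S$ in each part. We then try all densities. Everything here takes linear time, except for finding the partition.

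\paragraph{Regularity by contracting clouds.}
The vertices of a zig-zag product $G'\zz H$ are grouped into clouds, one for each vertex of $G'$. We apply weak regularity inside each cloud and merge its vertices into a few cells. What remains is an instance of the same problem on the smaller graph $G'$, and we recurse.

The errors must be summable, so level $j$ works to accuracy about $1/j^2$. This creates $2^{O(j^4)}$ cells per cloud, and needs gadgets of size $2^{O(j^4)}$. The number of cells does not compound across levels, because each contraction replaces the sparse gadget by a \emph{bounded} dense model. By level $j$ the graph has shrunk by a factor of $2^{\Omega(j^5)}$. Thus any polynomial-time algorithm for a single cloud gives linear time overall.

\paragraph{A power method without the logarithm.}
On an arbitrary expander, regularity reduces to approximating a top singular vector. The power method does this in $\Theta(\log n)$ passes over the graph. We simulate almost all of these passes on sparse vectors. One stage evaluates the next $t$ iterations at a small sample of vertices, using backward random walks, and then spreads these values by forward walks. The stage costs $n\cdot2^{-\Omega(t)}$ and adds relative noise $2^{-\Omega(t)}$. Halving $t$ from one stage to the next makes both the costs and the noise summable.

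\paragraph{Small lists over small alphabets.}
The list size bound requires most left vertices to estimate exponentially many statistics of the right side at once. A union bound with a spectral expander needs exponential degree. A random graph needs only polynomial degree, and the zig-zag product inherits this property from a constant-sized random gadget.

\section{Preliminaries}

We work in the unit-cost RAM with $O(\log n)$-bit words, and graphs are given by adjacency lists. Randomized algorithms can draw a uniform integer from a given range in unit time. None of our algorithms packs several symbols into a word. In running times and in the number of parts of a partition, $O(\cdot)$ may depend on every parameter other than $n$ and the failure probability $\beta\le1/2$. The letters $c$ and $C$ denote positive absolute constants. Expectations and norms $\|\cdot\|_p$ use the uniform probability measure unless another is specified, and $\Delta$ is relative Hamming distance.

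\paragraph{Expander graphs.}
Let $G=(L,R,E)$ be a $d$-regular bipartite multigraph with $|L|=|R|=n$. An edge $e$ has endpoints $\ell_e$ and $r_e$. For $w:E\to\R$ and $b:R\to\R$, define
\[
(M_wb)(\ell)=\E_{e\ni\ell}\,[w(e)\,b(r_e)].
\]
Let $A_G$ be this operator for $w\equiv1$, and let $\lambda(G)$ be the norm of $b\mapsto A_Gb-\E b$. We call $G$ an \emph{$(n,d,\lambda)$-expander} if $\lambda(G)\le\lambda$. By Chebyshev's inequality, every $S\subseteq R$ then satisfies
\begin{equation}\label{eq:sample}
\Pr_{\ell}\big[(A_G\one_S)(\ell)>|S|/n+\eps\big]\le\lambda^2/\eps^2,
\end{equation}
and the same holds with the sides exchanged.

\begin{fact}[Margulis, Gabber--Galil; see {\cite[Section 8]{HLW06}}]\label{fact:margulis}
For every perfect square $D$ and every $t\ge1$, the $t$-th power of the Margulis graph gives an explicit $(D,8^t,0.9^t)$-expander.
\end{fact}

\paragraph{Graph based codes.}
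Order the edges at each vertex. For $h\in\Sigma^E$, let $h_v\in\Sigma^d$ be its restriction to the edges at $v$. The \emph{Tanner code} with inner code $\cC_0\subseteq\Sigma^d$ is $\{h\in\Sigma^E: h_v\in\cC_0\text{ for all }v\}$. Given also an outer code $\cC_1\subseteq\cC_0^L$, the \emph{AEL code} consists of all $h\in\Sigma^E$ with $(h_\ell)_{\ell\in L}\in\cC_1$, read as words $(h_r)_{r\in R}$ over the alphabet $\Sigma^d$. Its rate is the product of the inner and outer rates.

The list $\cL(g,\tau)$ consists of the codewords within distance $\tau$ of $g$. In \emph{list recovery} with input size $k_0$, each coordinate comes with a set of at most $k_0$ symbols. The list at radius $\tau$ then consists of the codewords that miss these sets in at most a $\tau$ fraction of coordinates.

\begin{fact}[\cite{SS96,Zem01}]\label{fact:zemor}
If $\cC_0$ has distance at least $\delta_0$ and $\lambda\le\delta_0/8$, the Tanner code can be unique decoded from radius $\delta_0^2/8$ in deterministic time $O(n)$.
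\end{fact}

\begin{fact}[\cite{Spi96,GI05}]\label{fact:outer}
For every $\eps\in(0,1/2)$ there is an explicit infinite family of binary linear codes of rate at least $1-\eps$ that can be encoded, and unique decoded from radius $\eps^{O(1)}$, in deterministic linear time.
\end{fact}

These are the near-MDS additive codes of~\cite{GI05}, with each symbol written as $\poly(1/\eps)$ bits.

\paragraph{Regular partitions.}
We use the following one-sided form of weak regularity.

\begin{definition}
A partition of $R$ is \emph{$\gamma$-regular} for $w$ if $\|M_wb\|_1\le\gamma$ for every $b:R\to[-1,1]$ that has mean zero on each part. A \emph{$\gamma$-regularity algorithm} for a family of graphs takes $w:E\to\{0,1\}$ and returns a $\gamma$-regular partition with $O(1)$ parts.
\end{definition}

Every refinement of a $\gamma$-regular partition is $\gamma$-regular.

\begin{fact}[\cite{AN04}]\label{fact:AN}
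There is a deterministic polynomial-time algorithm that, given a rational matrix $F$, finds sets $S,S'$ with $|\one_S^\tp F\one_{S'}|\ge c\cdot\max a^\tp Fb$. The maximum is over vectors with entries in $[-1,1]$.
\end{fact}

\section{Weak Regularity for Iterated Zig-Zag Products}

\subsection{Abstract Weak Regularity Lemma}

A \emph{weighted graph} is a bipartite multigraph on $Y\cup U$ with a probability measure $\mu$ on its edges. The sets $Y$ and $U$ carry the marginals of $\mu$, which we take to have full support, and $\E_\times$ is expectation under the product of these marginals. Below, $a$ and $b$ range over functions from $Y$ and $U$ respectively to $[-1,1]$.

The graph has \emph{discrepancy} at most $\lambda$ if $|\E_\mu[ab]-\E_\times[ab]|\le\lambda$ for all $a,b$. An $(n,d,\lambda)$-expander has this property. For a function $f$ on the edges, let $\|f\|_\square=\max_{a,b}\E_\mu[fab]$. A function $\tilde w$ on $Y\times U$ is a \emph{$\gamma$-model} of a function $w$ on the edges if
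\[
\big|\E_\mu[wab]-\E_\times[\tilde wab]\big|\le\gamma\qquad\text{for all }a,b.
\]

\begin{definition}
For $\gamma'\le1$, a \emph{$(\gamma,\gamma')$-correlation oracle} takes a function $f$ on the edges with $\E_\mu f^2\le1$ and $|f|\le2/\gamma'$. It either returns $\{0,\pm1\}$-valued $a,b$ with $\E_\mu[fab]\ge\gamma'$, or correctly declares that $\|f\|_\square\le\gamma$.
\end{definition}

\begin{lemma}[\cite{FK96,TTV09}]\label{lem:FK}
Suppose that the discrepancy is at most $\lambda$ and $|w|\le1$. With at most $\gamma'^{-2}+1$ oracle calls, one can find a $(\gamma+\lambda/\gamma')$-model $\tilde w=\gamma'\sum_{i=1}^p a_i\otimes b_i$ of $w$, where $p\le\gamma'^{-2}$ and the $a_i,b_i$ are $\{0,\pm1\}$-valued.
\end{lemma}

\begin{proof}
Start with $\tilde w=0$. Call the oracle on $f=w-\tilde w$, add $\gamma' a\otimes b$ to $\tilde w$ if it returns a pair, and repeat. Each update lowers $\E_\mu f^2$ by at least $2\gamma'^2-\gamma'^2$. So there are at most $\gamma'^{-2}$ updates, $|\tilde w|\le1/\gamma'$ throughout, and every call is valid. At the end $\|w-\tilde w\|_\square\le\gamma$. Passing from $\E_\mu[\tilde wab]$ to $\E_\times[\tilde wab]$ changes each of the $p$ terms by at most $\gamma'\lambda$.
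\end{proof}

We need two versions of the dense model. The first asks for little expansion, and the second does not increase the range of the function.

\begin{lemma}[Dense models]\label{lem:model}
There is an absolute integer constant $C$ with the following property. Let $1/\gamma$ be an integer, let the discrepancy be at most $\lambda$, and let $|w|\le1$. In deterministic time polynomial in $1/\gamma$ and the input size, one can find a partition $\cP$ of $U$ into at most $2^{C/\gamma^2}$ parts and a $\gamma$-model $\tilde w$ of $w$ such that
\begin{enumerate}
\item[(i)] $|\tilde w|\le C/\gamma$, provided that $\lambda\le\gamma^2/C$; or
\item[(ii)] $|\tilde w|\le1$, provided that $\lambda\le2^{-C/\gamma^2}$.
\end{enumerate}
Each $\tilde w(y,\cdot)$ is constant on the parts of $\cP$, and its values are multiples of $\gamma/C$.
\end{lemma}

\begin{proof}
Fact~\ref{fact:AN} gives a $(\gamma/8,\gamma/C_0)$-correlation oracle for some absolute integer $C_0\ge8$. Let $C$ be a large multiple of $C_0$. In either case, Lemma~\ref{lem:FK} gives a $\gamma/4$-model $\tilde w$ with $|\tilde w|\le C_0/\gamma$. Let $\cP$ be the partition of $U$ by the values of the $b_i$, so that $|\cP|\le3^{C_0^2/\gamma^2}$. This proves (i).

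For (ii), set $w'(y,u)=\E_\mu[w\one_y\one_P]/\E_\times[\one_y\one_P]$ for $u\in P\in\cP$. Let $\bar b$ be the average of $b$ on each part. Then $\E_\times[w'ab]=\E_\mu[wa\bar b]$ and $\E_\times[\tilde wa\bar b]=\E_\times[\tilde wab]$, so $w'$ is a $\gamma/2$-model. Moreover,
\[
\E_\times\big[(|w'|-1)_+\big]\le\sum_{P\in\cP}\sum_{y\in Y}\big|\E_\mu[\one_y\one_P]-\E_\times[\one_y\one_P]\big|\le|\cP|\lambda\le\gamma/4,
\]
where each inner sum is bounded by the discrepancy, with $b=\one_P$ and a sign function $a$. Clip $w'$ to $[-1,1]$ and round it towards zero to multiples of $\gamma/C$. The total error is at most $\gamma$.
\end{proof}

\subsection{The Graphs}

Let $G'$ be a $D$-regular bipartite graph whose edges at each vertex are numbered by $[D]$. Let $H$ be a $d$-regular bipartite graph with both sides $[D]$, and let $\Gamma(x,i)$ be the $i$-th neighbor of its left vertex $x$. The zig-zag product $G'\zz H$~\cite{RVW02} replaces each vertex $v$ of $G'$ by the \emph{cloud} $\{v\}\times[D]$. If $e$ has number $x$ at $\ell_e$ and number $x'$ at $r_e$, then for all $i,j\in[d]$ there is an edge $(e,i,j)$ between $(\ell_e,\Gamma(x,i))$ and $(r_e,\Gamma(x',j))$.

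The product is $d^2$-regular. Its operator is $\tilde H^\tp\Pi\tilde H$, where $\tilde H$ applies $A_H$ in every cloud and $\Pi$ is a permutation. If $\tilde J$ averages over every cloud, then
\begin{equation}\label{eq:zigzag}
A_{G'\zz H}=\tilde J\Pi\tilde J+\tilde H^\tp\Pi(\tilde H-\tilde J)+(\tilde H^\tp-\tilde J)\Pi\tilde J.
\end{equation}
The first term applies $A_{G'}$ to the cloud averages. Hence $\lambda(G'\zz H)\le\lambda(G')+2\lambda(H)$.

\begin{definition}\label{def:family}
Fix an integer $T\ge7$, and put $D_j=64^{Tj^4}$ for $j\ge1$. Fix a regular bipartite graph $H_0$ with $D_1$ vertices on each side. Given $m\ge1$ and a perfect square $D^*$ with $m^2\le D^*\le D_{m+1}^2$, let $G_{m+1}$ consist of two vertices joined by $D^*$ parallel edges. Set
\[
G_j=G_{j+1}\zz H_j\qquad(j=m,\dots,1,0),
\]
where for $j\ge1$ the graph $H_j$ is given by Fact~\ref{fact:margulis} with $D=\deg G_{j+1}$ and $t=Tj^4$. The family $\cG(T,H_0)$ consists of all the resulting graphs $G_0$.
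\end{definition}

For $1\le j\le m$, the graph $G_j$ has degree $D_j$ and $n/(D_1\cdots D_j)$ vertices on each side, where $n=D_1\cdots D_mD^*$. The graph $G_0$ has degree $(\deg H_0)^2$, whatever the value of $T$, and can be built in time polynomial in $n$. The ranges of $n$ for consecutive $m$ overlap, so the ratio of consecutive sizes in the family tends to $1$. Finally,
\begin{equation}\label{eq:lambda}
\lambda(G_1)\le2\sum_{j\ge1}0.9^{Tj^4}\le4\cdot0.9^T,\qquad \lambda(G_0)\le2\lambda(H_0)+4\cdot0.9^T.
\end{equation}

\subsection{Contracting the Clouds}

A \emph{kernel} $\bw$ on a biregular bipartite graph assigns to each vertex $v$ a finite probability space $\Omega_v$ of \emph{cells}, and to each edge $e$ a function $w_e:\Omega_{\ell_e}\times\Omega_{r_e}\to\Q$. Its \emph{width} is $\max_v|\Omega_v|$ and its \emph{height} is $\max_e\|w_e\|_\infty$. The cells on each side are measured by choosing a uniform vertex and then one of its cells. For functions $a$ and $b$ from the left and right cells to $[-1,1]$, let
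\[
\bw(a,b)=\E_e\;\E_{p\sim\Omega_{\ell_e},\,q\sim\Omega_{r_e}}\big[w_e(p,q)\,a(p)\,b(q)\big].
\]

A kernel $\bw'$, possibly on another graph, is an \emph{$\eta$-contraction} of $\bw$ if two conditions hold. First, on each side its cells are the parts of a partition of the cells of $\bw$, with the induced measure. Second, $|\bw(a,b)-\bw'(\bar a,\bar b)|\le\eta$ for all $a,b$, where bars denote averages over the parts. Contractions compose, and their errors add.

\begin{lemma}[One level]\label{lem:contract}
Let $\bw$ be a kernel of height at most $B$ on $G'\zz H$, and let $1/\gamma$ be an integer. With one call to Lemma~\ref{lem:model} per cloud, one can find a $2B\gamma$-contraction of $\bw$ on $G'$ that has
\begin{enumerate}
\item[(i)] height at most $BC^3/\gamma^3$ and width at most $2^{C^3/\gamma^4}$, provided that $\lambda(H)\le\gamma^4/C^3$; or
\item[(ii)] height at most $B$ and width at most $2^{C/\gamma^2}$, provided that $\lambda(H)\le2^{-C/\gamma^2}$.
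\end{enumerate}
\end{lemma}

\begin{proof}
We first contract the left clouds. Fix a left vertex $v$ of $G'$. Choose an edge $e\ni v$ and indices $i,j$ uniformly, and then choose cells $p$ and $q$ at the left and right ends of $(e,i,j)$. Regard this sample as an edge between $y=(e,j,q)$ and $u=p$. This defines a weighted graph $\mu_v$, in which $U$ is the set of cells in the cloud of $v$.

Let $x$ be the number of $e$ at $v$, and let $z=\Gamma(x,i)$. The pair $(x,z)$ is a uniform edge of $H$. Given this pair, $y$ and $u$ are independent, the law of $y$ depends only on $x$, and the law of $u$ depends only on $z$. Therefore $\mu_v$ has discrepancy at most $\lambda(H)$, however many cells there are.

Apply Lemma~\ref{lem:model} to the function $w_{(e,i,j)}(p,q)/B$, obtaining $\cP_v$ and $\tilde w_v$. Merge the cloud into the single vertex $v$, whose cells are the parts of $\cP_v$. The edges are now the pairs $(e,j)$, and we give $(e,j)$ the function $(P,q)\mapsto B\,\tilde w_v((e,j,q),P)$. The old form is $\E_v\E_{\mu_v}[w\,a(p)b(q)]$, and the new form at $(\bar a,b)$ is $\E_v\E_\times[B\tilde w_v\,a(p)b(q)]$. So the new kernel is a $B\gamma$-contraction.

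Now contract the right clouds in the same way. For a right vertex $v$ of $G'$, choose $e\ni v$, an index $j$, and cells $P,q$ at the ends of $(e,j)$, and put $y=(e,P)$ and $u=q$. The discrepancy is again at most $\lambda(H)$, and the result is a kernel on $G'$.

For (ii), use Lemma~\ref{lem:model}(ii) with accuracy $\gamma$ in both steps. For (i), use Lemma~\ref{lem:model}(i). The first step raises the height to at most $BC/\gamma$, so we run the second with accuracy $\gamma^2/C$. This gives the stated bounds.
\end{proof}

\begin{theorem}[Deterministic regularity]\label{thm:det}
For every $\gamma\in(0,1)$ there is a $T_0$ such that, whenever $T\ge T_0$ and $\lambda(H_0)\le c\gamma^4$, the family $\cG(T,H_0)$ has a deterministic $\gamma$-regularity algorithm running in time $O(n)$.
\end{theorem}

\begin{proof}
We may assume that $1/\gamma$ is an integer. View $w$ as a kernel on $G_0$ with one cell per vertex. Lemma~\ref{lem:contract}(i), with accuracy $\gamma/8$, gives a $\gamma/4$-contraction on $G_1$ of height at most $B=(8C/\gamma)^3$. Its width is bounded in terms of $\gamma$ alone.

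For $j=1,\dots,m$, pass from $G_j$ to $G_{j+1}$ by Lemma~\ref{lem:contract}(ii), with accuracy $\gamma_j=\gamma/(16Bj^2)$. Choose $T_0$ so that $0.9^{Tj^4}\le2^{-C/\gamma_j^2}$ for all $j$, and so that the width on $G_1$ is at most $D_1$. Then every step is valid, and every kernel in step $j$ has width at most $D_j$. The errors sum to $\sum_j2B\gamma_j\le\gamma/4$.

The last kernel has a single vertex on each side. It is therefore a function on a weighted graph of discrepancy zero, between the left cells $Y$ and the right cells $U$. Divide it by $B$ and apply Lemma~\ref{lem:model} once more, with accuracy $\gamma/(4B)$. This partitions the right cells into $O(1)$ parts, and we pull the partition back to $R$. If $b$ has mean zero on each part, its pairing with the final model vanishes. Hence $\E_e[w(e)a(\ell_e)b(r_e)]\le3\gamma/4$ for all $a:L\to[-1,1]$, and so $\|M_wb\|_1\le\gamma$.

\emph{Running time.} The first step makes $O(n)$ calls on inputs of constant size. Step $j\ge1$ makes at most $2n/(D_1\cdots D_j)$ calls. Its clouds have at most $D_{j+1}^2$ vertices, its kernels have width at most $D_j$, and all probabilities and kernel entries have $O(j^5)$ bits. So each call takes time $O(D_{j+1}^{C'})$ for an absolute constant $C'$. Since $\sum_{i\le j}i^4\ge j^5/5$, the total time is at most
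\[
O(n)\cdot\sum_{j\ge1}64^{\,T\left(C'(j+1)^4-j^5/5\right)}=O(n).
\]
The final call and the pull-back obey the same bounds.
\end{proof}

\section{Weak Regularity for Arbitrary Expanders}

\subsection{A Linear-Time Power Method}

\begin{theorem}\label{thm:power}
Let $\theta\le1/2$ be a power of two, and let $G$ be an $(n,d,\lambda)$-expander with $\lambda\le\theta^9$. Let $w:E\to[-1,1]$ take rational values with a constant denominator. There is a randomized algorithm running in time $O(n\log(1/\beta))$ that, if $\|M_w\|\ge\theta$, finds with probability at least $1-\beta$ a nonzero $v$ with $\|M_wv\|_2\ge\frac12\|M_w\|\,\|v\|_2$.
\end{theorem}

In this subsection, $|\cdot|$ applied to a vector is the unnormalized Euclidean norm, and $N=2n$. Let $\sM$ be the symmetric $N\times N$ matrix with off-diagonal blocks $M_w$ and $M_w^\tp$, and let $\sA$ be the same matrix for $w\equiv1$. Put $\sigma=\|\sM\|=\|M_w\|\in[\theta,1]$, and let $\phi$ be a unit eigenvector with eigenvalue $\sigma$. Let $e_u$ be the indicator vector of a vertex $u$. For every vector-valued function $\Psi$ on $L\cup R$, expansion gives
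\begin{equation}\label{eq:vecmix}
\E_e\langle\Psi(\ell_e),\Psi(r_e)\rangle\le|\E\Psi|^2+\lambda\,\E|\Psi|^2.
\end{equation}

We may assume that $n$ is large. Let $t_1$ be the largest power of two with $\theta^{-18t_1}\le n$. The entries of $\sM^t$ are bounded in absolute value by those of $\sA^t$, so
\begin{equation}\label{eq:spread}
|\sM^te_u|^2\le1/n+\lambda^{2t},\qquad\text{which is at most }2\theta^{18t}\text{ when }t\le t_1.
\end{equation}

We first show that a random vertex is a good place to start. The tensoring step below is in the style of the local-to-global argument of~\cite{BRS11}.

\begin{lemma}\label{lem:start}
Let $\kappa_u=|\sM^{4t_1}e_u|/\sigma^{4t_1}$. At least a $\theta/16$ fraction of the vertices $u$ satisfy
\begin{equation}\label{eq:good}
\phi(u)^2\ge\theta/(8N)\qquad\text{and}\qquad\kappa_u^2\le192\,\theta^{-9}/N.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\sM$ has $k\ge1$ eigenvalues that are at least $\theta^2$. Their eigenvectors, rescaled, define $\Phi:L\cup R\to\R^k$ with $\E\,\Phi\Phi^\tp=I$. Let $\Psi=\Phi\Phi^\tp/|\Phi|$, with $\Psi=0$ where $\Phi=0$, and give matrices the Frobenius norm. Then $\E|\Psi|^2=k$. The matrix $\E\Psi$ is positive semidefinite with trace $\E|\Phi|\le\sqrt k$. Its eigenvalues are at most $1$, since $z^\tp\Psi z\le|\langle z,\Phi\rangle|$ for unit vectors $z$. So $|\E\Psi|^2\le\sqrt k$. By Cauchy--Schwarz and~\eqref{eq:vecmix},
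\[
(k\theta^2)^2\le\big(\E_e|\langle\Phi(\ell_e),\Phi(r_e)\rangle|\big)^2
\le\E_e\big[|\Phi(\ell_e)|\,|\Phi(r_e)|\big]\cdot\E_e\langle\Psi(\ell_e),\Psi(r_e)\rangle
\le k(\sqrt k+\lambda k).
\]
As $\lambda\le\theta^4/2$, this gives $k\le4\theta^{-8}$. The spectrum is symmetric, so at most $8\theta^{-8}$ eigenvalues have absolute value at least $\theta^2$.

By the choice of $t_1$ we have $\lambda^{4t_1}<1/n$, so~\eqref{eq:spread} gives $\tr\sM^{4t_1}\le4$. Hence
\[
\tr\sM^{8t_1}\le8\theta^{-8}\sigma^{8t_1}+4\theta^{8t_1}\le12\theta^{-8}\sigma^{8t_1}.
\]
Thus $\E_u\kappa_u^2\le12\theta^{-8}/N$, and the second condition fails with probability at most $\theta/16$.

Next let $X(u)=\sqrt N\,|\phi(u)|$, so that $\E X^2=1$. By~\eqref{eq:vecmix}, $\theta\le\E_e[X(\ell_e)X(r_e)]\le(\E X)^2+\lambda$, and so $(\E X)^2\ge\theta/2$. By the Paley--Zygmund inequality, the first condition holds with probability at least $\theta/8$.
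\end{proof}

A \emph{signed walk} $W_t(u)$ is the random vector $\pm e_{u'}$, where $u'$ is the end of a $t$-step random walk from $u$. Its sign is a product of independent signs, one of mean $w(e)$ for each step $e$. It can be sampled in time $O(t)$, and $\E\,W_t(u)=\sM^te_u$.

Let $t_*\ge4$ be a sufficiently large power of two, depending only on $\theta$. Put $t_{j+1}=t_j/2$, and let $m$ be the index with $t_m=t_*$. Set $B_j=\theta^{-12t_j}$ and $X_j=\theta^{-13t_j}$.

\begin{algo}[Sparse power iteration]\label{alg:power}\leavevmode
\begin{enumerate}
\item Choose a uniform vertex $u$. Let $z_1$ be the average of $\lceil N\theta^{t_1}\rceil$ independent copies of $W_{4t_1}(u)$.
\item For $j=1,\dots,m-1$, do the following. Split the vertices into consecutive groups of size $X_j$, padding the last group with dummies that contribute zero. Choose one uniform vertex from each group. For each chosen $v$, let $p_v$ and $q_v$ be independent averages of $B_j$ independent copies of $W_{t_j}(v)$. Set
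\[
z_{j+1}=X_j\sum_{v\text{ chosen}}\langle p_v,z_j\rangle\,q_v.
\]
\item Return $f=\sM^{t_*}z_m$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
Condition on a start vertex $u$ satisfying~\eqref{eq:good}, and write $\kappa=\kappa_u$. We have $z_{j+1}=\sM^{2t_j}z_j+\xi_j$ with $\E[\xi_j\mid z_j]=0$. So the mean of $z_j$ is $g_j=\sM^{s_j}e_u$, where $s_1=4t_1$ and $s_{j+1}=s_j+2t_j$. We measure stage $j$ in the Hilbert space norm
\[
[z]_j^2=|\sM^{t_j}z|^2+|z|^2/B_j.
\]
By~\eqref{eq:spread}, $[e_v]_j^2\le3\theta^{12t_j}$ for every vertex $v$.

\emph{Noise in one stage.} For the analysis, define $p_v$ and $q_v$ for every vertex $v$. Separating mean and variance, and using that $\sA$ is doubly stochastic, we get
\begin{align*}
\sum_v\E\langle p_v,z\rangle^2&\le|\sM^{t_j}z|^2+|z|^2/B_j=[z]_j^2,\\
\E[q_v]_{j+1}^2&\le[\sM^{t_j}e_v]_{j+1}^2+3\theta^{12t_{j+1}}/B_j\le7\theta^{18t_j}.
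\end{align*}
The groups contribute independently, and each vertex is chosen with probability $1/X_j$. Hence, conditioned on $z_j$,
\begin{equation}\label{eq:noise}
\E[\xi_j]_{j+1}^2\le X_j\sum_v\E\langle p_v,z_j\rangle^2\cdot\E[q_v]_{j+1}^2\le7\theta^{5t_j}[z_j]_j^2.
\end{equation}

\emph{Accumulated noise.} Let $\eta_j=\sigma^{-2(s_j+t_j)}\,\E[z_j-g_j]_j^2$. The exponent $2(s_j+t_j)$ grows by $3t_j$ from $j$ to $j+1$. Since $1/B_j\le\sigma^{2t_j}$ for all $j$, we have
\[
[\sM^{2t_j}y]_{j+1}^2\le2\sigma^{3t_j}[y]_j^2\quad\text{for every }y,\qquad\text{and}\qquad[g_j]_j^2\le2\kappa^2\sigma^{2(s_j+t_j)}.
\]
Now $z_{j+1}-g_{j+1}=\sM^{2t_j}(z_j-g_j)+\xi_j$, and the cross term has mean zero. Together with~\eqref{eq:noise} and $\sigma\ge\theta$, this gives
\[
\eta_{j+1}\le2\eta_j+7\theta^{2t_j}(\eta_j+2\kappa^2)\le3\eta_j+\theta^{t_j}\kappa^2.
\]
Also $\eta_1\le\theta^{-10t_1}\cdot3\theta^{12t_1}/(N\theta^{t_1})=3\theta^{t_1}/N$. Unrolling the recurrence, for every $j\le m$,
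\begin{equation}\label{eq:total}
\eta_j\le\Big(\frac3N+\kappa^2\Big)\sum_{i\ge0}3^i\theta^{2^it_*}.
\end{equation}
The series tends to zero as $t_*$ grows.

\emph{The output.} Let $s=s_m+t_*$ and $g=\sM^se_u$. Then $|g|\ge\sigma^s|\phi(u)|$ and $\E|f-g|^2\le\eta_m\sigma^{2s}$. By~\eqref{eq:good} and~\eqref{eq:total}, for large $t_*$ we have $\E|f-g|^2\le|g|^2/200$. So $|f-g|\le|g|/10$ with probability at least $1/2$.

By Cauchy--Schwarz, the ratios $|\sM^{i+1}e_u|/|\sM^ie_u|$ are nondecreasing in $i$. Their product over $s_1\le i<s$ is at least $\sigma^{s-s_1}|\phi(u)|/\kappa\ge\sigma^{s-s_1}\theta^5/40$. Since $s-s_1\ge t_*$, for large $t_*$ this forces $|\sM g|\ge0.9\sigma|g|$. It follows that $|\sM f|\ge0.8\sigma|g|\ge\sigma|f|/2$. Write $f=(f_L,f_R)$. Then either $v=f_R$ or, again by Cauchy--Schwarz, $v=M_w^\tp f_L$ is as required.

\emph{Running time.} Keep the current and next vectors in two arrays, with lists of their nonzero positions. Stage $j$ takes $O(t_jB_jN/X_j)=O(Nt_j\theta^{t_j})$ operations, and Step 1 costs no more than this bound for $j=1$. These costs sum to $O(n)$. Step 3 makes a constant number of passes over the graph.

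Each $z_j$ has the common denominator $\lceil N\theta^{t_1}\rceil\prod_{i<j}\theta^{-11t_i}\le n^{O(1)}$. We abort if some $|z_j|$ exceeds $n$, so all numbers have $O(\log n)$ bits. By~\eqref{eq:total}, $\E|z_j|^2\le B_j\,\E[z_j]_j^2=O(1)$, so an abort has probability $o(1)$.

One run therefore succeeds with probability at least $\theta/40$. We make $O(\log(1/\beta))$ runs and return the candidate with the largest value of $\|M_wv\|_2/\|v\|_2$.
\end{proof}

\subsection{A Linear-Time Correlation Oracle}

The inputs to the oracle are bounded only by $2/\gamma'$. To avoid a circular choice of $\gamma'$, the correlation that we find must not depend on this bound.

\begin{theorem}[Randomized regularity]\label{thm:rand}
The $(n,d,\lambda)$-expanders with $\lambda\le c\gamma^{108}$ have a randomized $\gamma$-regularity algorithm with failure probability $\beta$ and running time $O(n\log(1/\beta))$.
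\end{theorem}

\begin{proof}
Take $\gamma$ to be a power of two. Put $\gamma'=2^{-30}\gamma^{11}$, $B=2/\gamma'$, $\theta=\gamma/(2B)$ and $\Lambda=16B/\gamma$. For small $c$ we have $\lambda\le\theta^9\le1/\Lambda$. We construct a $(\gamma,\gamma')$-correlation oracle.

Given $f$, call a vertex $x$ \emph{heavy} if $\E_{e\ni x}f(e)^2>16/\gamma^2$. At most a $\gamma^2/16$ fraction of each side is heavy. Obtain $f'$ by zeroing $f$ on all edges at heavy vertices, and let $M=M_{f'}$. By Cauchy--Schwarz, $\|f-f'\|_1\le\gamma/2$.

Suppose that $\|f\|_\square>\gamma$. Then $\|M\|\ge\gamma/2$. Theorem~\ref{thm:power}, applied to $f'/B$, gives a vector $v$, which we normalize for the analysis so that $\|v\|_2=1$ and $\|Mv\|_2\ge\gamma/4$. Obtain $v'$ by zeroing the entries of $v$ larger than $\Lambda$ in absolute value. Then $\|v-v'\|_1\le1/\Lambda$, so
\[
\|M(v-v')\|_2\le B\,\big\|A_G|v-v'|\big\|_2\le B(1/\Lambda+\lambda)\le\gamma/8.
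\]
Thus $y=Mv'$ has $\|y\|_2\ge\gamma/8$. Pointwise, $y^2\le(16/\gamma^2)A_G(v'^2)$, and $\|A_G(v'^2)\|_2\le1+\lambda\Lambda\le2$. By H\"older's inequality,
\[
\|y\|_1\ge\|y\|_2^3/\|y\|_4^2\ge2^{-14}\gamma^5.
\]
Let $a=\sgn y$ and $b=\sgn(M^\tp a)$, with $\sgn0=0$. We have $\|M^\tp a\|_2\ge\E[v'\cdot M^\tp a]=\|y\|_1$, and $|M^\tp a|\le4/\gamma$ pointwise. Hence
\[
\E_e[f'ab]=\|M^\tp a\|_1\ge\tfrac\gamma4\,\|y\|_1^2\ge\gamma'.
\]
Both $a$ and $b$ vanish at heavy vertices, so $\E_e[fab]=\E_e[f'ab]$. The oracle computes this value. It returns $a,b$ if the value is at least $\gamma'$, and otherwise declares that $\|f\|_\square\le\gamma$. It errs only if Theorem~\ref{thm:power} fails.

Lemma~\ref{lem:FK} makes $O(1)$ calls and yields a $2\gamma$-model. The partition of $R$ by the values of its functions $b_i$ has $O(1)$ parts and is $2\gamma$-regular. Rescaling $\gamma$ and $\beta$ by constants completes the proof.
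\end{proof}

\section{Regularity Based Decoding}\label{sec:decoding}

This section follows the approach of~\cite{ST25,JS25}. One lemma serves both families of codes. Let $G$ be an $(n,d,\lambda)$-expander. Suppose that every vertex $v$ has a list $\cL_v\subseteq\Sigma^d$ of at most $K$ words, with $\cL_\ell\subseteq\cC_0$ for $\ell\in L$. For $h\in\Sigma^E$, let $\pi_h(\ell)=h_\ell$ if $h_\ell\in\cL_\ell$, and let $\pi_h(\ell)=\bot$ otherwise.

\begin{lemma}[Stitching local lists]\label{lem:stitch}
Let $\cC_0$ have distance at least $\delta_0$. With $K^2$ calls to a $\gamma$-regularity algorithm and $O(n)$ further time, one can find $O(1)$ maps $\pi:L\to\cC_0\cup\{\bot\}$ with the following property. Whenever $h_\ell\in\cC_0$ for all $\ell$ and $\Pr_r[h_r\notin\cL_r]\le\delta_0-\eps$, one of the maps satisfies
\[
\Pr_\ell[\pi(\ell)\ne\pi_h(\ell)]\le\eta:=4\lambda^2/\eps^2+8K^2\gamma/\eps.
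\]
\end{lemma}

\begin{proof}
Write $\cL_v=\{c_{v,1},c_{v,2},\dots\}$. For $s,t\in[K]$, let $w_{s,t}(e)=1$ if $c_{\ell_e,s}$ and $c_{r_e,t}$ both exist and disagree at $e$, and let $w_{s,t}(e)=0$ otherwise. Let $\cQ$ be the common refinement of $\gamma$-regular partitions for these functions.

Enumerate all tuples $b_1,\dots,b_K:R\to[0,1]$ that are constant on the parts of $\cQ$ and whose values are multiples of $\gamma$. For each tuple, compute $\tilde\psi_s=\sum_tM_{w_{s,t}}b_t$. Let $\pi(\ell)$ be the first word $c_{\ell,s}$ of $\cL_\ell$ with $\tilde\psi_s(\ell)<\eps/4$, or $\bot$ if there is none.

Fix $h$. Let $S_t=\{r:h_r=c_{r,t}\}$, $S=\bigcup_tS_t$ and $\psi_s=\sum_tM_{w_{s,t}}\one_{S_t}$. Then $\psi_s(\ell)$ is the fraction of edges at $\ell$ that go to $S$ and on which $c_{\ell,s}$ differs from $h$. It is zero if $c_{\ell,s}=h_\ell$. By~\eqref{eq:sample}, all but a $4\lambda^2/\eps^2$ fraction of the left vertices send at most a $\delta_0-\eps/2$ fraction of their edges outside $S$. At these vertices, $\psi_s(\ell)\ge\eps/2$ for every $c_{\ell,s}\ne h_\ell$.

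Consider the tuple in which $b_t$ is the average of $\one_{S_t}$ on each part, rounded down. Regularity gives $\|M_{w_{s,t}}(\one_{S_t}-b_t)\|_1\le2\gamma$, so $\sum_s\|\psi_s-\tilde\psi_s\|_1\le2K^2\gamma$. By Markov's inequality, outside an $8K^2\gamma/\eps$ fraction of $L$ we have $|\psi_s-\tilde\psi_s|<\eps/4$ for all $s$. Outside both exceptional sets, $\pi=\pi_h$.
\end{proof}

\subsection{Tanner Code}

\begin{theorem}[List decoding Tanner codes]\label{thm:tanner}
Let $\cC_0$ have distance at least $\delta_0$, and lists of size at most $K$ at a radius $\tau\le\delta_0$. Let $0<\eps<\delta_0\tau$, $\lambda\le\eps^2/500$ and $\gamma=\eps^3/(500K^2)$. Then the list $\cL(g,\delta_0\tau-\eps)$ of the Tanner code can be computed with $K^2$ calls to a $\gamma$-regularity algorithm and $O(n)$ further deterministic time.
\end{theorem}

\begin{proof}
At every vertex $v$, let $\cL_v$ be the list of $\cC_0$ at radius $\tau$ around $g_v$, and apply Lemma~\ref{lem:stitch}. For each resulting $\pi$, let every right vertex choose the word of $\cC_0$ that conflicts with $\pi$ on the fewest edges, ignoring edges from vertices labeled $\bot$. Run the decoder of Fact~\ref{fact:zemor} on the resulting word. Keep its output if it is a codeword within distance $\delta_0\tau-\eps$ of $g$.

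Let $h$ be in the list. By Markov's inequality, $h_v\notin\cL_v$ for at most a $\delta_0-\eps$ fraction of the vertices on each side. So some $\pi$ agrees with $\pi_h$ outside a set $Z\subseteq L$ of density at most $\eta\le\eps^2/60$.

Call $r\in R$ \emph{typical} if at most a $\delta_0-\eps/2$ fraction of its edges go to $\pi_h^{-1}(\bot)$, and less than an $\eps/4$ fraction go to $Z$. At a typical $r$, the word $h_r$ conflicts with $\pi$ on less than an $\eps/4$ fraction of the edges. Every other word of $\cC_0$ conflicts on more than an $\eps/4$ fraction. So $r$ chooses $h_r$. By~\eqref{eq:sample} and Markov's inequality, the fraction of atypical vertices is at most $4\lambda^2/\eps^2+4\eta/\eps\le\eps/12<\delta_0^2/8$. Hence the unique decoder returns $h$.
\end{proof}

With Theorem~\ref{thm:rand}, this proves Theorem~\ref{thm:intro-tanner}(i). For part (ii), use Theorem~\ref{thm:det} and~\eqref{eq:lambda}, taking $T$ large and $H_0$ from Fact~\ref{fact:margulis} with any $t\ge C\log(2K/\eps)$.

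\subsection{AEL Code}

\begin{theorem}[List recovering AEL codes]\label{thm:ael}
Let $\cC_0$ have distance at least $\tau$. Suppose that for input size $k_0$, its lists at radius $\tau$ have size at most $K$, where $K\ge k_0$. Let $\cC_1$ be unique decodable from radius $\dec$ in deterministic time $\mathcal T(n)$. Let $0<\eps<\tau$, $\lambda\le\eps\dec/4$ and $\gamma=\eps\dec/(16K^2)$. Then the AEL code can be list recovered up to radius $\tau-\eps$, for input size $k_0$, with $K^2$ calls to a $\gamma$-regularity algorithm and $O(n+\mathcal T(n))$ further deterministic time.
\end{theorem}

\begin{proof}
The lists $\cL_r$ are the input. They induce a set of at most $k_0$ symbols on each edge. Let $\cL_\ell$ be the list of $\cC_0$ at radius $\tau$ for the sets on the edges at $\ell$. Apply Lemma~\ref{lem:stitch} with $\delta_0=\tau$. In each resulting $\pi$, replace $\bot$ arbitrarily and run the decoder of $\cC_1$. Keep the outputs whose AEL encodings are within the required radius.

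Let $h$ be in the list. By~\eqref{eq:sample}, $h_\ell\in\cL_\ell$ for all but a $\lambda^2/\eps^2$ fraction of $L$. So some $\pi$ differs from $(h_\ell)_\ell$ on at most an $\eta+\lambda^2/\eps^2\le\dec$ fraction of $L$, and $h$ is found.
\end{proof}

List decoding is the case $k_0=1$. Theorem~\ref{thm:intro-ael} follows in the same way as Theorem~\ref{thm:intro-tanner}.

\section{List Decoding up to Capacity}

\subsection{Subspace Designs}

An $\F_2$-linear code $\cC\subseteq(\F_2^s)^n$ is a \emph{$(k,\alpha)$-design} if every subspace $V\subseteq\cC$ of dimension at most $k$ satisfies
\[
\E_i\dim V_i\le\alpha\dim V,\qquad\text{where }V_i=\{h\in V:h_i=0\}.
\]
Such a code has distance at least $1-\alpha$. The next two lemmas are known (see~\cite{CZ25,BCDZ25,GGH26}), and part (i) is due to Chen and Zhang. We include the short proofs.

\begin{lemma}\label{lem:lists}
Let $\cC$ be a $(k,\alpha)$-design.
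\begin{enumerate}
\item[(i)] For $1\le j\le k$, every ball of radius less than $\frac j{j+1}(1-\alpha)$ contains at most $j$ codewords.
\item[(ii)] If $k\ge k_0/\eps$, then for input size $k_0$ the lists at radius $1-\alpha-\eps$ have size less than $2^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix the center $g$. For a set $S$ of codewords, let $a_i(S)$ be the number that agree with $g$ at $i$. We show by induction that $\E_i(a_i(S)-1)_+\le\alpha(|S|-1)$ for $1\le|S|\le k+1$. This gives $\sum_{h\in S}\Delta(g,h)\ge(|S|-1)(1-\alpha)$, which implies the claim.

The case $|S|=1$ is trivial. Otherwise, choose an affine basis $h_0,\dots,h_u$ of $S$, and let $V$ be the span of the differences. Partition $S$ into $S_0,\dots,S_u$ according to the first $t$ for which a word lies in the affine span of $h_0,\dots,h_t$. Suppose that the words agreeing with $g$ at $i$ meet $m_i$ parts. Words from distinct parts are affinely independent, so $\dim V_i\ge m_i-1$. Hence
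\[
(a_i(S)-1)_+\le\dim V_i+\sum_t(a_i(S_t)-1)_+.
\]
The right side has mean at most $\alpha u+\alpha\sum_t(|S_t|-1)=\alpha(|S|-1)$.

(ii) Suppose that the list contains $k+1$ affinely independent words, and let $V$ be the span of their differences. If $a_i$ of them lie in the input set at $i$, then $\dim V_i\ge a_i-k_0$. Averaging gives $\alpha k\ge(k+1)(\alpha+\eps)-k_0$, which contradicts $k\ge k_0/\eps$.
\end{proof}

\begin{lemma}\label{lem:inner}
For $0<\eps<\alpha<1$, $s\ge(k+3)/\eps$ and every $d$, there is a $(k,\alpha)$-design in $(\F_2^s)^d$ of rate at least $\alpha-\eps$.
\end{lemma}

\begin{proof}
Take a random linear map from $\F_2^m$ to $(\F_2^s)^d$, with $m=\lceil(\alpha-\eps)sd\rceil$. There are at most $2^{mu+u^2d}$ ways to choose a $u$-dimensional space $V$ of messages and subspaces $V_1,\dots,V_d$ of $V$. The probability that the $i$-th symbol vanishes on $V_i$ for every $i$ is $2^{-s\sum_i\dim V_i}$. So the design inequality fails with probability at most $\sum_{u=1}^k2^{mu+u^2d-\alpha sdu}\le\sum_{u\ge1}2^{-2ud}<1$. The case $u=1$ also shows that the map is injective.
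\end{proof}

\subsection{From the Inner Code to AEL}

Fix $k$, and let $\cX$ be the set of subspaces of $\F_2^k$, so that $|\cX|\le2^{k^2}$. For $X\in\cX$, define $\varphi(X)\in[0,1]^\cX$ by $\varphi(X)_W=\frac1k\dim\big((X+W)/W\big)$. Let $\mathcal Z$ be the convex hull of these vectors. The \emph{deviation} of a graph is
\[
\dev(G)=\max_{f:R\to\mathcal Z}\ \E_\ell\big\|(A_Gf)(\ell)-\E f\big\|_\infty.
\]

The next lemma is a version of the local-to-global theorem of~\cite{GGH26}, with deviation in place of spectral expansion.

\begin{lemma}\label{lem:ltg}
Let $\cC_0$ be a $(k,\alpha)$-design, let $\cC_1$ be $\F_2$-linear with distance at least $\delta$, and let $\dev(G)\le\eps\delta/k$. Then the AEL code is a $(k,\alpha+\eps)$-design.
\end{lemma}

\begin{proof}
Suppose that $V$ is a counterexample of least dimension. Every proper subspace $W$ of $V$ satisfies the design inequality. Subtracting it from the violated inequality for $V$ gives
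\[
\E_r\dim\big((V_r+W)/W\big)>(\alpha+\eps)\dim(V/W).
\]
Let $W_\ell=\{h\in V:h_\ell=0\}$. This is a proper subspace for at least a $\delta$ fraction of $\ell\in L$. The map $h\mapsto h_\ell$ embeds $V/W_\ell$ in $\cC_0$, and for $e\ni\ell$ it sends $V_{r_e}$ to words that vanish at $e$. Since $\cC_0$ is a design,
\[
\E_{e\ni\ell}\dim\big((V_{r_e}+W_\ell)/W_\ell\big)\le\alpha\dim(V/W_\ell).
\]
Identify $V$ with a subspace of $\F_2^k$, and let $f(r)=\varphi(V_r)$. Whenever $W_\ell$ is proper, $(A_Gf)(\ell)$ and $\E f$ differ by more than $\eps/k$ in coordinate $W_\ell$. So $\dev(G)>\eps\delta/k$, a contradiction.
\end{proof}

Deviation behaves well under the zig-zag product, as do the nonlinear spectral gaps of~\cite{MN14}. Let $H^\tp$ denote $H$ with its sides exchanged.

\begin{lemma}\label{lem:dev}\leavevmode
\begin{enumerate}
\item[(i)] $\dev(G'\zz H)\le2^{k^2/2}\lambda(G')+\dev(H)+\dev(H^\tp)$.
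\item[(ii)] For $\xi,\lambda_0\in(0,1/2)$ there is a $d_0=\poly(k,1/\xi,1/\lambda_0)$ such that, for every perfect square $D$, some $(D,d_0,\lambda_0)$-expander $H$ has $\dev(H)\le\xi$ and $\dev(H^\tp)\le\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Averaging operators preserve $\mathcal Z$-valued functions and do not increase $\E\|\cdot\|_\infty$. So~\eqref{eq:zigzag} gives $\dev(G'\zz H)\le\dev(G')+\dev(H)+\dev(H^\tp)$. Bounding the maximum coordinate by the Euclidean norm gives $\dev(G')\le|\cX|^{1/2}\lambda(G')$. This proves (i).

For (ii), let $H'$ be the union of $d'$ independent uniform permutations $\pi_1,\dots,\pi_{d'}$ of $[D]$. By convexity, the maximum in $\dev(H')$ is attained at some $f:[D]\to\varphi(\cX)$. Fix such an $f$, and fix a coordinate $W_x$ and a sign $\sigma_x$ for each $x\in[D]$. There are at most $(2|\cX|^2)^D$ such choices. The sum
\[
\sum_{i\in[d']}\sum_{x\in[D]}\sigma_x\big(f(\pi_i(x))-\E f\big)_{W_x}
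\]
has mean zero, and changes by at most $2$ when two values of one permutation are swapped. Revealing the values one at a time, Azuma's inequality shows that it exceeds $\xi d'D$ with probability at most $\exp(-\xi^2d'D/8)$. For a suitable $d'=O(k^2/\xi^2)$, a union bound therefore gives an $H'$ with $\dev(H')\le\xi$ and $\dev(H'^\tp)\le\xi$.

Take $H''$ from Fact~\ref{fact:margulis} with $\lambda(H'')\le\lambda_0$ and degree $\poly(1/\lambda_0)$, and define $H$ by $A_H=A_{H'}A_{H''}$. Composing with an averaging operator on either side increases neither the deviation nor the second singular value.
\end{proof}

\subsection{Choosing the Components}

\begin{theorem}\label{thm:capacity}
Let $\rho,\eps>0$ with $\rho+\eps<1$, and let $k\ge1$. There is an explicit infinite family of $\F_2$-linear codes of rate at least $\rho$, over an alphabet of size $2^{\poly(k/\eps)}$, with the following properties.
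\begin{enumerate}
\item[(i)] For every $g$, we have $|\cL(g,1-\rho-\eps)|\le\lceil1/\eps\rceil$, and $\big|\cL\big(g,\frac j{j+1}(1-\rho-\eps)\big)\big|\le j$ for $1\le j\le k$.
\item[(ii)] The code can be encoded in deterministic time $O(n)$.
\item[(iii)] The list $\cL(g,1-\rho-\eps)$ can be computed in deterministic time $O(n)$.
\end{enumerate}
For any $k_0$, at the cost of a larger constant alphabet, the codes can also be list recovered for input size $k_0$ up to radius $1-\rho-\eps$ in deterministic time $O(n)$, with lists of constant size.
\end{theorem}

\begin{proof}
Put $\eps'=\eps^2/12$ and $K=\lceil1/\eps'\rceil$, and increase $k$ if necessary so that $k\ge K$. Fact~\ref{fact:outer} provides binary codes of rate at least $1-\eps'/2$ that are decodable from radius $2\dec$, where $\dec=\eps^{O(1)}$. With $c$ as in Theorem~\ref{thm:det}, set
\[
\gamma=\frac{\eps'\dec}{16K^2},\qquad\lambda_0=\min\Big\{c\gamma^4,\ \frac{\eps'\dec}{16}\Big\},\qquad\xi=\frac{\eps'\dec}{3k}.
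\]

\emph{The graph.} Choose $T\ge T_0(\gamma)$ with $2^{k^2/2}\cdot4\cdot0.9^T\le\min\{\xi,\lambda_0\}$. Let $H_0$ be given by Lemma~\ref{lem:dev}(ii) with $D=64^T$. Every $G\in\cG(T,H_0)$ has degree $d=d_0^2=\poly(k/\eps)$. By~\eqref{eq:lambda} and Lemma~\ref{lem:dev}(i), it satisfies $\lambda(G)\le\eps'\dec/4$ and $\dev(G)\le\eps'\dec/k$.

\emph{The inner code.} By Lemma~\ref{lem:inner}, there is a $(k,\rho+2\eps')$-design $\cC_0\subseteq(\F_2^s)^d$ of rate at least $\rho+\eps'$, with $s=\lceil(k+3)/\eps'\rceil$. Let $m$ be its dimension, and put $\tau=1-\rho-3\eps'$. Then $\cC_0$ has distance at least $\tau$. By Lemma~\ref{lem:lists}(i), its lists at radius $\tau$ have size at most $K$. Both $H_0$ and $\cC_0$ have constant size, and we find them by exhaustive search.

\emph{The outer code.} Take one of the binary codes, of large length $N_0$. Consecutive sizes in $\cG(T,H_0)$ have ratio tending to $1$, so some graph in the family has $N_0\le nm\le(1+\eps'/2)N_0$. Pad the codewords with zeros and group the bits into $n$ symbols of $\F_2^m\cong\cC_0$. The resulting code $\cC_1$ has rate at least $1-\eps'$. It is decodable from radius $\dec$ in linear time, and in particular has distance at least $\dec$.

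\emph{The AEL code.} Its rate is at least $(1-\eps')(\rho+\eps')\ge\rho$, and its alphabet has size $2^{sd}$. Encoding runs the outer encoder, applies the inner encoder $n$ times, and permutes the symbols. This proves (ii). Theorems~\ref{thm:ael} and~\ref{thm:det} decode up to radius $\tau-\eps'\ge1-\rho-\eps$, which proves (iii).

By Lemma~\ref{lem:ltg}, the code is a $(k,\rho+\eps^2/4)$-design. So (i) follows from Lemma~\ref{lem:lists}(i), since for $j=\lceil1/\eps\rceil$ we have
\[
\frac j{j+1}\Big(1-\rho-\frac{\eps^2}4\Big)\ge1-\rho-\frac{\eps^2}4-\frac\eps{1+\eps}>1-\rho-\eps.
\]

For list recovery, increase $k$ further so that $k\ge k_0/\eps'$, and then use $K=2^k$ in the definition of $\gamma$. Lemma~\ref{lem:lists}(ii) bounds the lists of both the inner code and the AEL code by $2^k$.
\end{proof}

\begin{corollary}\label{cor:binary}
For every $\eps\in(0,1/2)$ there is an explicit family of binary linear codes of rate $\Omega(\eps^3)$ that can be encoded, and list decoded up to radius $1/2-\eps$ with lists of constant size, in deterministic linear time.
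\end{corollary}

\begin{proof}
In every large dimension there are binary linear codes of rate $\Omega(\eps^2)$ whose lists at radius $(1-\eps)/2$ have size at most some $k_0=k_0(\eps)$~\cite{ZP81}. Take the list recoverable code of Theorem~\ref{thm:capacity} with rate $\eps/2$, radius $1-\eps$ and input size $k_0$, enlarging $s$ if necessary. Concatenate it with such a binary code. If at most a $1/2-\eps$ fraction of the bits are wrong, then at most a $\frac{1-2\eps}{1-\eps}\le1-\eps$ fraction of the blocks have error rate above $(1-\eps)/2$. List decode each block by exhaustive search, run list recovery, and discard the outputs that are too far from the received word.
\end{proof}

\end{document}
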